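# Sum-of-Squares Is Not Optimal for Refuting Random CSPs over Large Alphabets

Claude

*Autonomous unpublished manuscript*

## Abstract

To refute a random constraint satisfaction problem (CSP) is to certify an upper bound on the fraction of its constraints that can be satisfied. The Sum-of-Squares (SoS) hierarchy is the strongest known general method for this task, and its failure is routinely read as evidence that every efficient algorithm fails. Whether SoS is indeed optimal for noise-tolerant average-case problems is a basic question in the area.

We show that SoS can be suboptimal by a polynomial factor. For a random unique game with $n$ variables and $q\ge n^C$ labels, a polynomial-time algorithm certifies that the value is at most $n^{-C/(C+1)+\varepsilon}$, and it tolerates adversarial corruptions. In contrast, the SoS relaxation of degree $2d\le\sqrt n$ has value at least $1/(64d\sqrt n)$ on *every* such game. The two bounds separate for all $C>1$. For large $C$, SoS needs degree $n^{1/2-\varepsilon}$ to match polynomial time. We obtain the same kind of separation for certifying that small subgraphs of an Erdős–Rényi graph are sparse. In both cases, a constant-degree polynomial of the input already gives the refutation.

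Our pseudoexpectations are stationary states of Markov dynamics in which some rates are *negative*. Their positivity reduces to one local inequality, which we prove by charging the negative rates to stars.

## 1 Introduction

In a refutation problem, we receive a random instance of a maximization problem and must output an upper bound on its optimum. The bound has to be correct on every input and small on most inputs. Refuting random CSPs is the central example, and its presumed difficulty underlies results in hardness of approximation, learning theory and cryptography.

Much of the evidence for this difficulty comes from the Sum-of-Squares (SoS) hierarchy of semidefinite programs. Over a fixed alphabet, SoS attains the standard trade-offs for refuting random CSPs [AOW15, RRS17], and nearly matching SoS lower bounds are known [KMOW17]. The picture is similar for planted clique [BHK+16] and for tensor and sparse PCA [HKP+17]. These results suggest that SoS may be an optimal algorithm for broad classes of average-case problems [BKS13, BS14].

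Some qualification is needed, since Gaussian elimination refutes random parity systems that SoS cannot [Gri01, Sch08]. But Gaussian elimination does not survive noise, so the usual proposal is that SoS is optimal among noise-tolerant algorithms. Barak's list of open problems [Bar14] asks whether SoS can be considered optimal in the average case, and what role noise plays in this.

We give a negative answer for random CSPs over polynomially large alphabets. The algorithm that beats SoS is combinatorial, runs in polynomial time and tolerates adversarial noise. It wins by a polynomial factor, even against SoS of polynomial degree.

### 1.1 Our contributions

A *unique game* with $n$ variables and $q$ labels specifies a permutation $\pi_{ij}$ of $[q]$ for every pair $i<j$. An assignment $a\in[q]^n$ satisfies the constraint $ij$ if $a_j=\pi_{ij}(a_i)$. In a *random* game, the permutations are independent and uniform.

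We encode assignments by indicators $x_{i,a}$, so the fraction of satisfied constraints is
$$\operatorname{val}(x)=\binom n2^{-1}\sum_{i<j}\sum_{a\in[q]}x_{i,a}\,x_{j,\pi_{ij}(a)} .$$
The *value* of the game is the maximum of $\operatorname{val}$. An SoS lower bound is given by a pseudoexpectation $\tilde{\mathbb E}$, defined in Section 2.1. Throughout, $c>0$ denotes an absolute constant.

**Theorem 1.1.** *Consider any unique game with $n$ variables and any number of labels.*

1. *(Objective) For every integer $2\le d\le\sqrt n/2$, there is a degree-$2d$ pseudoexpectation with $\tilde{\mathbb E}[\operatorname{val}]\ge \dfrac1{64d\sqrt n}$.*
2. *(Axiom) For every integer $d$ with $\log_2 n\le d\le n^{1/3}/11$, there is a degree-$(2d+4)$ pseudoexpectation that satisfies the axiom $\operatorname{val}\ge \dfrac{c}{d^{3/2}\sqrt n}$.*

**Theorem 1.2.** *For all constants $C,\varepsilon>0$, there is a polynomial-time algorithm that outputs an upper bound on the value of any unique game, such that the following hold for a random game with $q\ge n^C$.*

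1. *(Refutation) With high probability, the output is at most $\theta:=n^{-C/(C+1)+\varepsilon}$.*
2. *(Robustness) With high probability, for every $\eta$ and every way of replacing an $\eta$ fraction of the permutations, the output is at most $\theta+O_{C,\varepsilon}(\eta)$.*
3. *(Low degree) There is a constant-degree polynomial $Z$ in the indicators $\mathbf 1[\pi_{ij}(a)=b]$ such that $\mathbb E[Z^2]=o(1)$ and, for large $n$, $Z\ge1$ on every game of value at least $\theta$.*

Comparing the two theorems gives the separation.

**Corollary 1.3.** *Let $C>1$ and $\varepsilon>0$. On a random unique game with $q\ge n^C$, a polynomial-time algorithm certifies, with high probability, a bound that SoS cannot certify in degree $n^{\frac{C-1}{2(C+1)}-\varepsilon}$.*

For example, when $q=n^3$ the algorithm certifies $n^{-3/4+\varepsilon}$, while SoS of degree $n^{1/8}$ cannot certify $o(n^{-5/8})$.

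The phenomenon also occurs with Boolean variables and independent edges.

**Theorem 1.4.** *Fix $\alpha,\beta\in(0,1)$, $\varepsilon>0$ and $0<\delta<\min(\alpha,1-\beta)/3$. Let $k=\lfloor n^\alpha\rfloor$, $p=n^{-\beta}$ and $d=\lfloor n^\delta\rfloor$. With high probability over $G\sim\mathcal G_{n,p}$:*

1. *There is a degree-$(2d+4)$ pseudoexpectation over $\{x\in\{0,1\}^n:\sum_v x_v=k\}$ that satisfies the axiom*
$$\sum_{uv\in E(G)}x_ux_v\ \ge\ c\,d^{-3/2}\,k\sqrt{\min(k,np)} .$$
2. *A polynomial-time algorithm certifies that every $k$ vertices span at most $k^{2-\beta+\varepsilon}$ edges. If any $m$ edges are added to $G$, its bound grows by $O(m)$.*

The second item is essentially the log-density bound of Bhaskara et al. [BCCFV10]. The first item exceeds it by a polynomial factor whenever $\alpha<1/2<\beta$ and $\delta,\varepsilon$ are small.

Our last result isolates the reasoning that SoS lacks. A *star forest* is a graph whose components are stars or isolated vertices, so it has fewer edges than vertices.

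**Theorem 1.5.** *For every integer $2\le d\le\sqrt n/4$, there is a degree-$2d$ pseudoexpectation over the edge indicators of $n$-vertex star forests under which the expected number of edges is at least $c\,n^{3/2}/d$.*

Thus, even given every polynomial equation that holds on star forests, SoS of degree $n^{o(1)}$ cannot prove a bound of $n^{1.49}$ edges. In particular, it cannot prove such a bound for graphs that exclude a fixed cycle or a path with three edges.

### 1.2 The optimality question

Any claim that SoS is optimal refers to a formulation of the problem. We use the standard one, whose variables describe the solution. Within it, we allow SoS to use every equation valid on the solution space and to take the objective as an axiom. We make no claim about programs with auxiliary variables, or with constraints that hold only after the solution has been modified.

This distinction explains why Theorem 1.4 is consistent with [BCCFV10]. The relaxations in that work require the subgraph to have large *minimum* degree. This loses little, because a dense graph can be pruned to one of large minimum degree. Our results show that the pruning step has real power: the standard hierarchy cannot reproduce its effect without polynomial degree.

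### 1.3 Our approach

The usual route to an average-case SoS lower bound is pseudocalibration [BHK+16], which starts from a planted distribution that low-degree polynomials cannot detect. By Theorem 1.2(3), no such distribution exists in our regime. We construct the pseudoexpectation in three steps.

1. We define a continuous-time process on assignments, each of whose moves overwrites some variables. Certain moves receive negative rates.
2. We show that such a process has a stationary pseudoexpectation whenever its quadratic variation is a sum of squares on low-degree polynomials.
3. We verify this condition by charging the negative rates to moves that plant stars.

The value of the pseudoexpectation then follows from a single stationarity equation. No random matrix estimates are needed, which is why Theorem 1.1 holds for every game.

The algorithm checks by exhaustive search that no constant-size part of the game is unusually satisfiable. A local-to-global theorem from extremal graph theory turns this into a bound on the value.

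### 1.4 Related work

**Algorithms that beat SoS.** Like Gaussian elimination, lattice basis reduction surpasses SoS on some nearly noiseless problems [DK22, ZSWB22]. The closest earlier work is by Kothari, Lin and Manohar [KLM26]. They strongly refute semirandom linear systems over $\mathbb F_2$ with $2^{O(n/\log n)}$ equations in time $2^{O(n/\log n)}$, and they show that SoS needs degree $\Omega(n)$. That separation tolerates noise. Its gap in value is a constant factor, and the running time it rules out for SoS is $N^{O(\log\log N)}$ in the input size $N$. In Corollary 1.3 with $q=n^C$, the gap in value is $N^{\Omega(1)}$ and persists at degree $N^{\Omega(1)}$. In the worst case, Kurpisz, Leppänen and Mastrolilli [KLM17] found an unbounded SoS gap for a tractable scheduling problem.

**Low-degree polynomials.** Kothari, Vempala, Wein and Xu [KVWX23] defined refutation by low-degree polynomials and noted that no implication between their framework and SoS was known. Theorem 1.2(3) is a strong separation in their sense, so low-degree refutation does not imply SoS refutation. Recent counterexamples to low-degree predictions [BHJK25, JV26, Mao26] concern the different situation in which low-degree polynomials fail.

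**Dense subgraphs.** For $\alpha\le1/2$, Jones, Potechin, Rajendran and Xu [JPRX23] proved that SoS of polynomial degree has value at least $k^{2-\beta-\varepsilon}$ on $\mathcal G_{n,p}$. Theorem 1.4 raises this exponent throughout the region $\alpha<1/2<\beta$. The idea of certifying sparsity through constant-size witnesses is from [BCCFV10].

**Synchronization.** Unique games with a planted assignment are synchronization problems, where the scale $n^{-1/2}$ appears as the threshold of the eigenvector method [Sin11]. Consistency of cycles is an established tool for tolerating heavy corruption in that setting [LSL24].

**Techniques.** Blekherman, Raymond, Singh and Thomas [BRST20] showed that the Blakley–Roy inequality for odd paths has no SoS certificate. Theorem 1.5 is a related failure, by a polynomial factor and at polynomial degree. The quadratic variation we use is the *carré du champ* of Markov semigroup theory [BGL14], and Lemma 3.2 adapts the standard positivity argument for Lindblad generators [Lin76]. Inequalities for univariate polynomials have been used before to absorb negative terms in a pseudoexpectation, for instance by Potechin [Pot20].

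### 1.5 Organization of the paper

Section 2 gives definitions and states the two external results we use. Section 3 constructs pseudoexpectations from dynamics, assuming an inequality that we prove in Section 4. Section 5 derives the lower bounds, and Section 6 gives the algorithm. Appendix A turns the objective into an axiom.

## 2 Preliminaries

### 2.1 The Sum-of-Squares algorithm

Let $\Omega$ be a nonempty subset of a finite Boolean cube. Write $\mathcal F_d=\mathcal F_d(\Omega)$ for the space of real functions on $\Omega$ that are restrictions of polynomials of degree at most $d$.

**Definition 2.1 (Pseudoexpectation).** A *degree-$2d$ pseudoexpectation over $\Omega$* is a linear map $\tilde{\mathbb E}:\mathcal F_{2d}\to\mathbb R$ with $\tilde{\mathbb E}[1]=1$ and $\tilde{\mathbb E}[f^2]\ge0$ for all $f\in\mathcal F_d$.

**Definition 2.2 (Satisfying an axiom).** A degree-$(2d+4)$ pseudoexpectation *satisfies the axiom* $h\ge0$, where $h\in\mathcal F_2$, if $\tilde{\mathbb E}[hf^2]\ge0$ for all $f\in\mathcal F_d$.

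Since $\tilde{\mathbb E}$ acts on functions, it annihilates every polynomial of degree at most $2d$ that vanishes on $\Omega$. Hence no degree-$2d$ SoS proof can bound a function $h$ by less than $\tilde{\mathbb E}[h]$, whichever equations are used to describe $\Omega$. Likewise, Definition 2.2 rules out a degree-$(2d+2)$ refutation of the system $\{x\in\Omega,\ h\ge0\}$. A pseudoexpectation over a subset of $\Omega$ gives one over $\Omega$ by restricting functions.

**Fact 2.3.** *A degree-$2d$ pseudoexpectation gives each monomial of degree at most $d$ a value in $[0,1]$. The set of all degree-$2d$ pseudoexpectations is compact.*

*Proof.* Such a monomial $m$ satisfies $m=m^2$ and $1-m=(1-m)^2$. By Cauchy–Schwarz, a product of two such monomials has value in $[-1,1]$. These products span $\mathcal F_{2d}$, and the defining conditions are closed. ∎

### 2.2 Label graphs

Let $U=U_1\sqcup\dots\sqcup U_k$ be a finite set partitioned into nonempty *blocks*. A *transversal* is a vector $x\in\{0,1\}^U$ with exactly one 1 in each block. In a graph, $N(v)$ denotes the set of neighbors of $v$.

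**Definition 2.4 (Rainbow graph).** A graph on $U$ is *rainbow* if, for every vertex $v$, the set $\{v\}\cup N(v)$ meets each block at most once.

The *label graph* of a unique game has blocks $\{i\}\times[q]$ and an edge between $(i,a)$ and $(j,\pi_{ij}(a))$ for all $i<j$ and $a\in[q]$. It is rainbow and has degree $n-1$. Assignments correspond to transversals, and satisfied constraints correspond to induced edges.

### 2.3 Two external results

**Theorem 2.5 (M. Riesz [Rie14]).** *Let $\theta_j=(2j-1)\pi/(2m)$. Every real trigonometric polynomial $F$ of degree at most $m$ satisfies*
$$F'(0)=\sum_{j=1}^{2m}\frac{(-1)^{j-1}}{4m\sin^2(\theta_j/2)}\,F(\theta_j).$$

We write $v(F)$ and $e(F)$ for the numbers of vertices and edges of a graph $F$.

**Theorem 2.6 (Janzer, Sudakov and Tomon [JST22, Theorem 1.4]).** *For all $\rho>1$ and $\varepsilon>0$ there is an integer $t$ such that the following holds for all large $k$. Every $k$-vertex graph of average degree at least $k^{1-1/\rho+\varepsilon}$ has a nonempty subgraph $F$ with $v(F)\le t$ and $e(F)\ge\rho\, v(F)$.*

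## 3 Dynamics with Negative Rates

### 3.1 Motivation for the negative rates

Consider a label graph of degree $\Delta$. To *plant* a set of labels is to overwrite the corresponding variables with them.

Suppose that we plant each label at rate 1 and each edge at rate $\lambda$. Planting an edge satisfies one constraint, but it destroys the other satisfied constraints at its endpoints. So nothing is gained by raising $\lambda$ beyond $1/\Delta$.

We can formally undo this damage. Along with planting $uv$ at rate $\lambda$, we plant each of $u$ and $v$ at rate $-\lambda$. Now a constraint is created at rate $\lambda q$ and destroyed at rate $O(q)$, for any $\lambda$. The stationary value should then be of order $\lambda$.

For $\lambda\gg1/\Delta$, this no longer describes a random process, and the resulting functional need not be nonnegative on squares. Its negative terms involve sums of Taylor coefficients over a neighborhood $N(v)$. Such a sum is the derivative of a polynomial in the direction that plants a sparse random subset of $N(v)$. A low-degree polynomial with a large derivative must also take large values. We can therefore pay for these terms by occasionally planting a random *star*.

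We can afford to plant stars at a rate of order $1/\Delta$. This turns out to support $\lambda\approx1/\sqrt\Delta$, which reflects the fact that a star has spectral radius $\sqrt\Delta$ although its average degree is below 2.

### 3.2 Stationary pseudoexpectations

**Definition 3.1 (Moves and generators).** A *move* is a map $\phi:\Omega\to\Omega$ that sets a fixed set of coordinates to fixed values and leaves the others unchanged. Given moves $\phi$ with real rates $w_\phi$, let
$$\mathcal Lf=\sum_\phi w_\phi\,(f\circ\phi-f),\qquad \Gamma(f)=\sum_\phi w_\phi\,(f\circ\phi-f)^2 .$$

Moves do not increase degree, so $\mathcal L$ maps each $\mathcal F_j$ to itself. Also $\mathcal L1=0$, and expanding the square gives
$$\mathcal L(f^2)=2f\,\mathcal Lf+\Gamma(f).\tag{1}$$

**Lemma 3.2 (Stationarity).** *Suppose that there are linear maps $B_1,\dots,B_m:\mathcal F_d\to\mathcal F_d$ with $\Gamma(f)=\sum_j(B_jf)^2$ for all $f\in\mathcal F_d$. Then there is a degree-$2d$ pseudoexpectation with $\tilde{\mathbb E}[\mathcal Lh]=0$ for all $h\in\mathcal F_{2d}$.*

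*Proof.* Fix a basis $(e_a)$ of $\mathcal F_d$ and identify functions with their coordinate vectors. Let $\Lambda$ be the matrix of $\mathcal L$ on $\mathcal F_d$. For a symmetric matrix $X$, define
$$\mathsf p(X)=\sum_{a,b}X_{ab}\,e_ae_b,\qquad \mathcal A(X)=\Lambda X+X\Lambda^{\mathsf T},\qquad \mathcal B(X)=\sum_jB_jXB_j^{\mathsf T}.$$
By (1), the identity $\mathcal L\,\mathsf p(X)=\mathsf p((\mathcal A+\mathcal B)X)$ holds for $X=ff^{\mathsf T}$. By linearity it holds for all symmetric $X$. Hence
$$e^{s\mathcal L}(f^2)=\mathsf p\big(e^{s(\mathcal A+\mathcal B)}(ff^{\mathsf T})\big).$$

Let $s\ge0$. The map $e^{s\mathcal A}:X\mapsto e^{s\Lambda}Xe^{s\Lambda^{\mathsf T}}$ preserves positive semidefiniteness. So does $e^{s\mathcal B}$, by its power series. By the Lie product formula, so does
$$e^{s(\mathcal A+\mathcal B)}=\lim_{r\to\infty}\big(e^{s\mathcal A/r}e^{s\mathcal B/r}\big)^r .$$
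Therefore $e^{s\mathcal L}(f^2)$ is a sum of squares for every $f\in\mathcal F_d$.

Fix $x_0\in\Omega$. It follows that $\tilde{\mathbb E}_s[h]:=(e^{s\mathcal L}h)(x_0)$ is a degree-$2d$ pseudoexpectation for each $s\ge0$. The average of these over $s\in[0,T]$ is again a pseudoexpectation, and its value on $\mathcal Lh$ is
$$\big(\tilde{\mathbb E}_T[h]-\tilde{\mathbb E}_0[h]\big)/T .$$
By Fact 2.3, this tends to 0 as $T\to\infty$, and the averages have a limit point. Take $\tilde{\mathbb E}$ to be that limit point. ∎

### 3.3 The star rates

Fix an integer $D\ge1$, a real number $\Delta\ge4D^2$, and a graph $H$ of maximum degree at most $\Delta$. Let $\mathcal K$ be the family of vertex sets contained in $\{v\}\cup N(v)$ for some $v$. A function $g:\mathcal K\to\mathbb R$ has *degree at most $D$* if it has the form
$$g(S)=\sum_{A\subseteq S,\ |A|\le D}c_A .$$
Equivalently, $g$ is a polynomial of degree at most $D$ in the indicators $s_v=\mathbf 1[v\in S]$. We abbreviate $g(\{v\})$ and $g(\{u,v\})$ to $g(v)$ and $g(uv)$.

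Let $\tau\in[1/(4D^2),1]$ be the random variable supplied by Lemma 4.1 below. Given $\tau$, let $T_v$ contain each vertex of $N(v)$ independently with probability $\tau$.

**Definition 3.3 (Star rates).** Let $\lambda=1/(8D\sqrt\Delta)$. Define the linear functional $W=W_{\rm star}+\lambda W_{\rm edge}$ on functions $g:\mathcal K\to\mathbb R$ by
$$W_{\rm star}(g)=\sum_vg(v)+\frac1\Delta\sum_v\mathbb E\left[\frac{g(T_v)+g(T_v\cup\{v\})}{\tau}\right],$$
$$W_{\rm edge}(g)=\sum_{uv\in E(H)}\big(g(uv)-g(u)-g(v)\big).$$
The *star rates* are the coefficients $w_S$ in $W(g)=\sum_{S\in\mathcal K}w_S\,g(S)$.

The functional $W_{\rm star}$ has nonnegative coefficients. The first property we need is that vertices are overwritten at a bounded rate.

**Lemma 3.4.** *For every vertex set $A$, we have $W(\mathbf 1[S\cap A\neq\emptyset])\le4|A|$.*

*Proof.* Every term of $W_{\rm edge}$ is nonpositive on this indicator. For a single vertex $a$,
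$$W_{\rm star}(\mathbf 1[a\in S])=1+\frac1\Delta\sum_{v\in N(a)}\mathbb E\Big[\frac{2\tau}{\tau}\Big]+\frac1\Delta\mathbb E\Big[\frac1\tau\Big]\le1+2+\frac{4D^2}\Delta\le4 .$$
Now use $\mathbf 1[S\cap A\ne\emptyset]\le\sum_{a\in A}\mathbf 1[a\in S]$. ∎

The second property is the main step of the lower bound. We prove it in Section 4.

**Theorem 3.5 (Star inequality).** *If $g:\mathcal K\to\mathbb R$ has degree at most $D$ and $g(\emptyset)=0$, then $W(g^2)\ge0$.*

**Corollary 3.6.** *Let $D=rd$. Suppose that each $S\in\mathcal K$ is assigned a move $x\mapsto x^S$ of $\Omega$, with $x^\emptyset=x$. Suppose also that, for each fixed $x$, every coordinate of $x^S$ has degree at most $r$ as a function of $S$. Let $\mathcal Lh(x)=\sum_Sw_S\,(h(x^S)-h(x))$. Then there is a degree-$2d$ pseudoexpectation with $\tilde{\mathbb E}[\mathcal Lh]=0$ for all $h\in\mathcal F_{2d}$.*

*Proof.* The functions $g$ in Theorem 3.5 form a subspace of $\mathbb R^{\mathcal K}$, and $W(g^2)$ is a positive semidefinite quadratic form on it. So there are reals $b_{j,S}$ such that, on this subspace,
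$$W(g^2)=\sum_j\Big(\sum_Sb_{j,S}\,g(S)\Big)^2 .$$
For $f\in\mathcal F_d$ and $x\in\Omega$, the function $g(S)=f(x^S)-f(x)$ lies in the subspace. Hence $\Gamma(f)=\sum_j(B_jf)^2$, where
$$B_jf(x)=\sum_Sb_{j,S}\,\big(f(x^S)-f(x)\big).$$
Each $B_j$ is linear and maps $\mathcal F_d$ to itself, so Lemma 3.2 applies. ∎

## 4 Charging the Negative Rates to Stars

### 4.1 A bound on derivatives

**Lemma 4.1.** *For every $D\ge1$, there is a finitely supported random variable $\tau\in[1/(4D^2),1]$ such that every real polynomial $P$ of degree at most $D$ with $P(0)=0$ satisfies*
$$P'(0)^2\le4D^2\,\mathbb E\big[P(\tau)^2/\tau\big].$$

*Proof.* Use Theorem 2.5 with $m=2D$, and let $\omega_j=1/(4m\sin^2(\theta_j/2))$. Taking $F(\theta)=\sin m\theta$ shows that $\sum_j\omega_j=m$. Choose $j$ with probability $\omega_j/m$ and put $\tau=\sin^2\theta_j$. Each $\theta_j$ is at distance at least $\pi/(2m)$ from $\pi\mathbb Z$, so $\tau\ge\sin^2(\pi/(2m))\ge1/m^2$.

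Since $P(0)=0$, the function $F(\theta)=P(\sin^2\theta)/\sin\theta$ is a trigonometric polynomial of degree less than $m$, and $F'(0)=P'(0)$. Thus
$$|P'(0)|\le m\,\mathbb E\big[|P(\tau)|/\sqrt\tau\big].$$
Square both sides and apply Jensen's inequality. ∎

### 4.2 Proof of the star inequality

*Proof of Theorem 3.5.* Write $g(S)=\sum_{A\subseteq S}c_A$, where $c_\emptyset=0$ and $c_A=0$ for $|A|>D$. Then $g(v)=c_v$ and $g(uv)=c_u+c_v+c_{uv}$. For each edge,
$$g(uv)^2-g(u)^2-g(v)^2=2c_uc_v+2c_{uv}(c_u+c_v)+c_{uv}^2 .$$
Dropping the last term and grouping the others by vertex gives
$$W_{\rm edge}(g^2)\ge\sum_vc_vz_v,\qquad\text{where } z_v:=\sum_{u\in N(v)}(c_u+2c_{uv}).$$
Put $\sigma_v=\mathbb E\big[(g(T_v)^2+g(T_v\cup\{v\})^2)/\tau\big]$. Then
$$W(g^2)\ge\sum_v\Big(c_v^2+\frac{\sigma_v}\Delta+\lambda c_vz_v\Big).\tag{2}$$
We show that each summand is nonnegative.

Fix $v$ and consider the polynomials
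$$P(y)=\sum_{A\subseteq N(v)}c_A\,y^{|A|},\qquad Q(y)=\sum_{A\subseteq N(v)}\big(c_A+c_{A\cup\{v\}}\big)\,y^{|A|}.$$
Both have degree at most $D$, and
$$P(0)=0,\qquad Q(0)=c_v,\qquad z_v=2Q'(0)-P'(0).$$
Moreover, $P(\tau)=\mathbb E[g(T_v)\mid\tau]$ and $Q(\tau)=\mathbb E[g(T_v\cup\{v\})\mid\tau]$.

Apply Lemma 4.1 to $P$ and to $Q-c_v$. Using Jensen's inequality and $1/\tau\le4D^2$, we obtain
$$P'(0)^2\le4D^2\,\mathbb E\Big[\frac{g(T_v)^2}\tau\Big],\qquad Q'(0)^2\le8D^2\,\mathbb E\Big[\frac{g(T_v\cup\{v\})^2}\tau\Big]+32D^4c_v^2 .$$
Therefore
$$z_v^2\le5\big(P'(0)^2+Q'(0)^2\big)\le40D^2\sigma_v+160D^4c_v^2 .$$
Since $\lambda^2=1/(64D^2\Delta)$ and $\Delta\ge4D^2$, it follows that $\lambda^2z_v^2\le\sigma_v/\Delta+c_v^2$. Hence
$$|\lambda c_vz_v|\le\tfrac12c_v^2+\tfrac12\lambda^2z_v^2\le c_v^2+\frac{\sigma_v}{2\Delta},$$
so the summand in (2) is nonnegative. ∎

## 5 The Lower Bounds

### 5.1 Unique games

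**Theorem 5.1.** *Let $H$ be a rainbow graph with blocks of size at most $q$ and maximum degree at most $\Delta$. For every integer $2\le d\le\sqrt\Delta/2$, there is a degree-$2d$ pseudoexpectation over the transversals such that*
$$\tilde{\mathbb E}[x_ux_v]\ge\frac1{64\,dq\sqrt\Delta}\qquad\text{for every edge } uv\in E(H).$$

*Proof.* Each $S\in\mathcal K$ meets each block at most once. Let $x^S$ agree with $S$ on the blocks that $S$ meets, and with $x$ on the others. This is a move, and for $u\in U_i$,
$$(x^S)_u=s_u+x_u\Big(1-\sum_{u'\in U_i}s_{u'}\Big).$$
So Corollary 3.6 applies with $r=1$ and $D=d$. Let $\tilde{\mathbb E}$ be the pseudoexpectation it provides.

Fix an edge $uv$ with $u\in U_i$ and $v\in U_j$. Splitting into cases according to how $S$ meets these two blocks gives
$$\mathcal L(x_ux_v)=a+b\,x_v+b'x_u-\kappa\,x_ux_v,$$
where
$$\begin{aligned}
a&=W(\mathbf 1[u,v\in S]), & b&=W(\mathbf 1[u\in S,\ S\cap U_j=\emptyset]),\\
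\kappa&=W(\mathbf 1[S\cap(U_i\cup U_j)\ne\emptyset]), & b'&=W(\mathbf 1[v\in S,\ S\cap U_i=\emptyset]).
\end{aligned}$$
We bound these coefficients in turn.

1. On the indicator defining $a$, the functional $W_{\rm edge}$ equals 1. So $a\ge\lambda$.
2. On the indicator defining $b$, only edges from $u$ to $U_j$ contribute to $W_{\rm edge}$. The only such edge is $uv$, and it contributes $-1$. The singleton $\{u\}$ contributes 1 to $W_{\rm star}$. So $b\ge1-\lambda\ge0$, and likewise $b'\ge0$.
3. By Lemma 3.4, $\kappa\le8q$.

Stationarity and Fact 2.3 now give
$$8q\,\tilde{\mathbb E}[x_ux_v]\ \ge\ \kappa\,\tilde{\mathbb E}[x_ux_v]\ =\ a+b\,\tilde{\mathbb E}[x_v]+b'\,\tilde{\mathbb E}[x_u]\ \ge\ \lambda=\frac1{8d\sqrt\Delta}.\qquad∎$$

*Proof of Theorem 1.1(1).* Apply Theorem 5.1 to the label graph with $\Delta=n$. Each constraint consists of $q$ edges. ∎

### 5.2 Dense subgraphs

**Proposition 5.2.** *Let $G$ have $n$ vertices, $M$ edges and maximum degree at most $\Delta_0$. Let $k\le n$ and $\Delta=\min(k,\Delta_0)$. For every integer $2\le d\le\sqrt\Delta/2$, there is a degree-$2d$ pseudoexpectation over the $k$-subsets of $V(G)$ with*
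$$\tilde{\mathbb E}\Big[\sum_{uv\in E(G)}x_ux_v\Big]\ge\frac{M}{n\Delta_0}\cdot\frac{k\sqrt\Delta}{2^{11}d}.$$

*Proof.* Partition the vertices uniformly at random into $k$ blocks whose sizes differ by at most one. Each block has size at most $2n/k$, and two given vertices share a block with probability at most $1/k$. Independently, select each edge with probability $\sigma=\Delta/(8\Delta_0)$.

Discard a selected edge $uv$ if $u$ and $v$ share a block, or if another selected edge joins one endpoint to the block of the other. Given that $uv$ is selected, it is discarded with probability at most $1/k+2\Delta_0\sigma/k\le1/2$, since $k\ge16$.

The remaining edges form a rainbow graph $H$, whose maximum degree is therefore at most $\Delta$. For some outcome, $H$ has at least $M\Delta/(16\Delta_0)$ edges. Apply Theorem 5.1 to $H$ with $q=2n/k$. Every transversal is a $k$-subset, and the other edges of $G$ contribute nonnegatively by Fact 2.3. ∎

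**Remark 5.3.** The proposition applies to every regular graph. For the incidence graph of points and non-vertical lines in $\mathbb F_\ell^2$, with $\ell$ prime and $k\le\ell$, it gives $\Omega(k^{3/2}/d)$ incidences. The true maximum is $O(k^{22/15})$ [SdZ17]. So in this formulation, SoS of degree $k^{o(1)}$ cannot improve the exponent $3/2$ given by Cauchy–Schwarz.

### 5.3 Star forests

*Proof of Theorem 1.5.* Let $H$ be the balanced complete bipartite graph on $[n]$, and let $\Omega$ consist of the star forests contained in $H$. Every $S\in\mathcal K$ induces in $H$ either a star or an edgeless graph.

Let $x^S$ be obtained from $x$ by deleting all edges that meet $S$ and then adding $H[S]$. This is a move of $\Omega$. For $uv\in E(H)$,
$$(x^S)_{uv}=x_{uv}(1-s_u)(1-s_v)+s_us_v,$$
and all other coordinates are zero. So Corollary 3.6 applies with $r=2$, $D=2d$ and $\Delta=n\ge4D^2$.

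For $uv\in E(H)$ we have $\mathcal Lx_{uv}=a-\kappa x_{uv}$, where
$$a=W(\mathbf 1[u,v\in S])\ge\lambda,\qquad \kappa=W(\mathbf 1[S\cap\{u,v\}\ne\emptyset])\le8 .$$
Stationarity and Fact 2.3 give $\tilde{\mathbb E}[x_{uv}]\ge\lambda/8=1/(128d\sqrt n)$. Sum over the $\lfloor n^2/4\rfloor$ edges of $H$. ∎

## 6 The Refutation Algorithm

Fix $\rho>1$ and an integer $t$. Call a nonempty graph $F$ *dense* if $e(F)\ge\rho\,v(F)$.

**Definition 6.1 (Witness).** A *witness* is a dense graph on at most $t$ vertices that has no dense proper subgraph. Let $Z(H)$ be the number of subgraphs of $H$ that are witnesses.

Every dense graph on at most $t$ vertices contains a witness. The count $Z$ is a polynomial of degree at most $t^2$ in the edge indicators of $H$.

**Lemma 6.2.** *Let $H$ be a random graph on $N$ vertices in which any $e\le t^2$ given edges are all present with probability at most $(2p)^e$. If $Np^\rho=o(1)$, then $\mathbb E[Z(H)^2]=o(1)$.*

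*Proof.* We first check that the union of two witnesses $F,F'$ is dense. This is clear if $F=F'$. Otherwise $F\cap F'$ is a proper subgraph of one of them, so $e(F\cap F')\le\rho\,v(F\cap F')$. Inclusion–exclusion then gives $e(F\cup F')\ge\rho\,v(F\cup F')$.

The union has at most $t^2$ edges, and the pair $(F,F')$ has one of $O(1)$ isomorphism types. A type whose union has $v\ge1$ vertices contributes $O(N^vp^{\rho v})=o(1)$ to $\mathbb E[Z^2]$. ∎

*Proof of Theorem 1.2.* Choose $\rho>1+1/C$ with $1/\rho\ge C/(C+1)-\varepsilon/3$. Take $t$ from Theorem 2.6 with parameters $\rho$ and $\varepsilon/3$. If $n$ is too small for that theorem, the algorithm outputs 1. Otherwise it does the following.

1. While the label graph of the remaining constraints contains a witness, pick one and remove every constraint that contributes an edge to it.
2. Let $b$ be the number of removed constraints. Output $\big(b+n^{2-1/\rho+\varepsilon/3}\big)\big/\binom n2$.

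The running time is $(nq)^{O(t)}$, which is polynomial in the input size.

For correctness, fix any game and any assignment. The remaining constraints that it satisfies form an $n$-vertex subgraph of the remaining label graph. This subgraph contains no witness, so by Theorem 2.6 it has fewer than $n^{2-1/\rho+\varepsilon/3}$ edges. Hence the output is an upper bound on the value.

When $Z=0$ we have $b=0$, and for large $n$ the output is less than $\theta$. In particular, $Z\ge1$ on every game of value at least $\theta$.

In a random game, any $e\le t^2$ given label edges are all present with probability at most $(q-e)^{-e}\le(2/q)^e$, once $n$ is large. Also
$$nq\cdot q^{-\rho}\le n^{1-C(\rho-1)}=o(1).$$
By Lemma 6.2, $\mathbb E[Z^2]=o(1)$, so $Z=0$ with high probability. This proves items 1 and 3.

Finally, suppose that $Z=0$ and that an $\eta$ fraction of the constraints is then replaced. Every witness in the new game uses a replaced constraint. So step 1 runs at most $\eta\binom n2$ times, and $b\le t^2\eta\binom n2$. This proves item 2. ∎

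*Proof of Theorem 1.4(2).* Choose $\rho>1/\beta$ with $1/\rho\ge\beta-\varepsilon/2$, and take $t$ from Theorem 2.6 with parameters $\rho$ and $\varepsilon/2$. Delete the edges of witnesses, one witness at a time, until none remains. Output the number of deleted edges plus $k^{2-\beta+\varepsilon}$.

This bound is valid by Theorem 2.6, applied to each $k$-vertex subgraph of what remains. Since $np^\rho=o(1)$, Lemma 6.2 shows that $G$ contains no witness with high probability. If $m$ edges are then added, every witness uses one of them, so at most $t^2m$ edges are deleted. ∎

## 7 Conclusion

We have shown that the standard SoS hierarchy can lose a polynomial factor to a simple, noise-tolerant algorithm on natural random instances. Noise tolerance is therefore not enough to justify reading an SoS lower bound as evidence of hardness. In our examples, SoS treats a graph of large spectral radius as though it had large average degree.

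Our separations need either a growing alphabet or a sparse solution. They leave open whether SoS is optimal for random CSPs with a fixed predicate, such as 3SAT. They also concern the standard formulations, and it would be interesting to know whether some other separation survives the addition of minimum-degree constraints. Finally, we have not determined whether the factor $1/d$ in Theorem 1.1(1) is tight.

## Appendix A: Imposing the Objective as an Axiom

We split the instance into $7d$ independent parts. A degree-$d$ monomial involves at most $d$ of them, which will keep the objective large under any degree-$d$ reweighting.

**Lemma A.1.** *Let $d\ge\max(3,\log_2n)$ and $\Omega=\Omega_1\times\dots\times\Omega_{7d}$. For each $l$, let $V_l$ be a sum of at most $n^2$ functions in $\mathcal F_2(\Omega_l)$ with values in $\{0,1\}$. Suppose that each $\Omega_l$ has a degree-$12d$ pseudoexpectation giving $V_l$ value at least $\mu\ge1$. Then $\Omega$ has a degree-$(2d+4)$ pseudoexpectation that satisfies the axiom $\sum_lV_l\ge d\mu$.*

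*Proof.* **Step 1: controlling the variance.** Fix $l$, write $V=V_l$, and let $M_j$ be the value of $V^j$ under the given pseudoexpectation. Both $V$ and $n^2-V$ are sums of squares of elements of $\mathcal F_2$. Hence $0\le M_{j+1}\le n^2M_j$ for $j\le2d+2$.

Let $j\ge0$ be the least index with $M_jM_{j+2}\le2M_{j+1}^2$. Before this index is reached, the ratio $M_{i+1}/M_i$ more than doubles at every step. The ratio starts at $M_1\ge\mu\ge1$ and never exceeds $n^2\le4^d$. So $j$ exists and $j\le2d$.

Reweight the given pseudoexpectation by $V^j/M_j$, and call the result $\tilde{\mathbb E}_l$. Since $V^j$ is a sum of squares of elements of $\mathcal F_{2j}$, this is a pseudoexpectation of degree at least $12d-4j\ge2d+4$. It satisfies
$$\mu_l:=\tilde{\mathbb E}_l[V_l]=M_{j+1}/M_j\ge\mu,\qquad\tilde{\mathbb E}_l[(V_l-\mu_l)^2]\le\mu_l^2 .$$

**Step 2: one part.** Write $f\in\mathcal F_d(\Omega_l)$ as $a+g$, where $a$ is a constant and $\tilde{\mathbb E}_l[g]=0$. Put $\|g\|^2=\tilde{\mathbb E}_l[g^2]$. Since $\tilde{\mathbb E}_l[V_lg^2]\ge0$, Cauchy–Schwarz gives
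$$\tilde{\mathbb E}_l[V_lf^2]\ge\mu_la^2-2\mu_l|a|\,\|g\|\ge\mu_l\big(\tfrac12a^2-2\|g\|^2\big).$$
The left side is nonnegative and $\mu_l\ge\mu$, so we may replace $\mu_l$ by $\mu$. As $\|f\|^2=a^2+\|g\|^2$, we get
$$\tilde{\mathbb E}_l[V_lf^2]\ge\mu\big(\tfrac12\|f\|^2-\tfrac52\|g\|^2\big).\tag{3}$$

**Step 3: the product.** Let $\tilde{\mathbb E}=\bigotimes_l\tilde{\mathbb E}_l$. This is a degree-$(2d+4)$ pseudoexpectation, because a tensor product of positive semidefinite forms is positive semidefinite.

Given $f\in\mathcal F_d(\Omega)$, split each tensor factor into its constant and mean-zero parts. This gives an orthogonal decomposition $f=\sum_Af_A$, where $f_A$ has mean zero in each factor $l\in A$ and is constant in the others. Each monomial of $f$ involves at most $d$ factors, so only sets with $|A|\le d$ occur.

Inequality (3) compares two quadratic forms, so it survives tensoring with the positive semidefinite forms of the other factors. Thus
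$$\tilde{\mathbb E}[V_lf^2]\ge\mu\Big(\tfrac12\|f\|^2-\tfrac52\sum_{A\ni l}\|f_A\|^2\Big).$$
Summing over $l$ yields
$$\tilde{\mathbb E}\Big[\sum_lV_lf^2\Big]\ge\mu\Big(\frac{7d}2-\frac{5d}2\Big)\|f\|^2=d\mu\,\tilde{\mathbb E}[f^2].\qquad∎$$

In both applications below, the full objective is $\sum_lV_l$ plus further $\{0,1\}$-valued functions $I\in\mathcal F_2$. These preserve the axiom, since $\tilde{\mathbb E}[If^2]=\tilde{\mathbb E}[(If)^2]\ge0$.

*Proof of Theorem 1.1(2).* Choose $7d$ disjoint groups of $m=\lfloor n/(7d)\rfloor$ variables, and fix the labels of all other variables. Since $d\le n^{1/3}/11$, we have $m\ge144d^2$. So Theorem 1.1(1) applies to each group with $6d$ in place of $d$. The number $V_l$ of satisfied constraints inside group $l$ then has value at least
$$\mu=\frac{\binom m2}{384\,d\sqrt m}\ge1 .$$
Apply Lemma A.1, and note that $d\mu/\binom n2=\Omega(d^{-3/2}n^{-1/2})$. ∎

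*Proof of Theorem 1.4(1).* Choose $7d$ disjoint sets of $n'=\lfloor n/(14d)\rfloor$ vertices. Let $k'=\lfloor k/(7d)\rfloor$, and let $\Omega_l$ consist of the $k'$-subsets of the $l$-th set. Among the other vertices, fix $k-7dk'$ to 1 and the rest to 0.

Since $n'p=n^{\Omega(1)}$, a Chernoff bound shows that with high probability all degrees in all $7d$ induced subgraphs lie in $[n'p/2,\,2n'p]$. Put $\Delta_0=2n'p$ and
$$\Delta=\min(k',\Delta_0)=\Theta(\min(k,np)/d).$$
By the choice of $\delta$, we have $\Delta\ge144d^2$ for large $n$.

Proposition 5.2, with $6d$ in place of $d$, therefore gives the edge count in each set a value of at least $\mu=\Omega(k'\sqrt\Delta/d)$. This is at least 1 for large $n$. Lemma A.1 now gives the axiom with right-hand side
$$d\mu=\Omega\big(d^{-3/2}\,k\sqrt{\min(k,np)}\big).\qquad∎$$
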